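\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}\def\E{{\mathbb E}}\def\P{{\mathbb P}}\def\cA{{\mathbb A}}
\def\cM{{\mathcal M}}\def\cE{{\mathcal E}}\def\cD{{\mathcal D}}
\def\div{{\rm div}}\def\Tr{{\rm Tr}}\def\Var{{\rm Var}}
\def\Ai{A_{\rm int}}\def\Ae{A_{\rm ext}}\def\AD{A^R_{\rm Dir}}\def\AN{A^R_{\rm Neu}}

\title{Embedded correctors and polydisperse media:\\ a generalized central limit theorem for stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of elliptic boundary value problems in a medium containing Poisson distributed balls of random radii, in every dimension $d\ge2$ and at every finite contrast. If the volume of a ball has finite variance, the fluctuations are Gaussian at the central limit scale, and this moment condition is sharp. If the volume has infinite variance and lies in the domain of attraction of a stable law of index $\alpha\in(1,2]$, the fluctuations are driven by an $\alpha$-stable white noise. To leading order they are then proportional, realization by realization, to those of the volume fraction. The factor is given by an embedded corrector problem, and it is exactly the one in Bruggeman's differential scheme. We deduce the limit law of the error of the Dirichlet, Neumann and self-consistent approximations of the homogenized matrix when $\alpha<d/(d-1)$. For ordered phases, no other use of the same sample achieves a better rate.
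\end{abstract}

\section{Introduction}

Let $D\subset\R^d$, $d\ge2$, be a smooth bounded domain, let $g\in C^\infty(\overline D)$ and $h\in C^\infty(\overline D)^d$, and let $\cA$ be a stationary ergodic, uniformly elliptic matrix field. For large $R$, consider
\begin{equation}\label{eq:pb}
u^R\in g+H^1_0(D),\qquad -\div\big(\cA(R\,\cdot)\nabla u^R+h\big)=0\ \text{ in }D .
\end{equation}
The function $u^R$ converges to the solution $u^\star$ of the same problem with a constant matrix $A^\star$ in place of $\cA(R\,\cdot)$, see \cite{JKO}. In practice $A^\star$ is estimated from one sample of size $R$, and one needs to know the size and the law of the resulting error.

\medskip

Canc\`es, Ehrlacher, Legoll, Stamm and Xiang \cite{CELSX} estimate $A^\star$ by placing the sample in a homogeneous infinite medium. Their method is aimed at polydisperse spherical inclusions, and they prove that it converges, without a rate. Strongly polydisperse media are difficult for the quantitative theory, because a few large inclusions create correlations on all scales.

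\medskip

For short-range correlations, the fluctuations are of order $R^{-d/2}$ \cite{GO,AKM} and are asymptotically Gaussian \cite{Nolen,BSW,GN,GM,DGO}. Functions of correlated Gaussian fields are treated in \cite{DFG}. Non-Gaussian limits have been obtained in dimension one, where \eqref{eq:pb} is solved explicitly \cite{GB}. For Poisson inclusions with unbounded radii, Duerinckx and Gloria established multiscale Poincar\'e inequalities of first and second order \cite{DG1,DG2}. These control variances and distances to a Gaussian law. The usual engineering rule for the size of a representative volume is also based on the variance \cite{Kanit}. For heavy-tailed radii, however, we shall see that the variance does not even give the order of magnitude of the typical error. Stable limits are known for sums of random grains \cite{KLNS} and for pointwise functions of such sums, such as the covered volume \cite{Surgailis}. To our knowledge, they have not been obtained for \eqref{eq:pb}, whose solution depends on the medium in a nonlinear and nonlocal way.

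\medskip

In this article, we prove that the classical alternative between Gaussian and stable limits for sums of independent variables holds for \eqref{eq:pb}, under the same conditions on the volume of one inclusion. In the case of infinite variance the result is explicit. If $\theta^R$ is the volume fraction of the inclusions in the sample and $\theta$ is its mean, the effective matrices $A^R$ computed from the sample satisfy
$$
A^R=A^\star+\frac{\theta^R-\theta}{1-\theta}\,P+\text{lower order fluctuations}+O(R^{-1}),
$$
where $P$ is the polarization matrix of one inclusion embedded in the \emph{homogenized} medium. This is one step of Bruggeman's differential scheme \cite{Bruggeman}. That scheme gives the exact value of $A^\star$ for hierarchical media with infinitely separated scales \cite{Avellaneda,Milton}, and is otherwise an approximation. Here it gives the leading fluctuations exactly, for a fixed distribution of radii and at any volume fraction.

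\medskip

The proof has two ingredients. First, adding a large inclusion changes the energy by an amount given by an embedded corrector problem. Second, the numerous small inclusions contribute less than the few large ones. The second point is delicate at high contrast. Intersecting large inclusions create singular fields, which amplify the effect of the small ones, and controlling this requires a moment of the local energy of order larger than $\alpha$. Meyers' estimate alone gives an order barely larger than one. We show that, when it is applied separately to each dyadic class of radii, an arbitrarily small Meyers gain is enough to pass $\alpha$.

\medskip

The article is organized as follows. Section~\ref{sec:setting} describes the medium and the effective matrices. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:special} makes them explicit in two special cases.

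\section{Stochastic homogenization of a polydisperse medium}\label{sec:setting}

Fix $0<\lambda\le\Lambda$, and let $\cM$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\lambda,\Lambda]$. We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $B=B_1$ and $m(r)=|B_r|$. Throughout, $R\ge2$. Constants $C,c>0$ may depend on the law of the medium and on $D,g,h$, but not on $R$ or on any other length scale.

\subsection{Theoretical setting}

Let $\nu\neq0$ be a finite measure on $[1,\infty)$ with $\int m\,d\nu<\infty$. Let $\eta$ be a Poisson process of points $z=(x,r)\in\R^d\times[1,\infty)$ with intensity $dz=dx\,\nu(dr)$. The balls $B_r(x)$, $(x,r)\in\eta$, are called grains, and $\chi$ is the indicator of their union. Given two distinct matrices $\Ai,\Ae\in\cM$, we set
$$
\cA=\chi\Ai+(1-\chi)\Ae,\qquad \theta=\E\chi=1-e^{-\int m\,d\nu}\in(0,1).
$$
The field $\cA$ is stationary and ergodic. For $p\in\R^d$, let $E_p=p+\nabla w_p$ be the stationary, square integrable gradient field of mean $p$ with $\div(\cA E_p)=0$. Then $A^\star p=\E[\cA E_p]$, and we put $J_p=\cA E_p-A^\star p$. Almost surely, $\cA(R\,\cdot)$ $G$-converges to $A^\star$ on bounded domains. The classical corrector result \cite{JKO} reads
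\begin{equation}\label{eq:corr}
o_R:=\E\int_D\Big|\nabla u^R-\sum_{i=1}^d\partial_iu^\star\,E_{e_i}(R\,\cdot)\Big|^2\longrightarrow0\qquad(R\to\infty).
\end{equation}

We study the energy
$$
\cE^R=\cE^R(g,h)=\min_{v\in g+H^1_0(D)}\int_D\nabla v\cdot\cA(R\,\cdot)\nabla v+2h\cdot\nabla v .
$$
It determines the linear observables of the solution, since for smooth $h'$
\begin{equation}\label{eq:polar}
4\int_Dh'\cdot\nabla u^R=\cE^R(g,h+h')-\cE^R(g,h-h').
\end{equation}

Let $\Phi(t)=\int_{\{m\le t\}}m^2\,d\nu$. We distinguish two regimes.
\begin{itemize}
\item[(F)] \emph{Finite variance:} $\Phi$ is bounded. We then set $\alpha=2$.
\item[(I)] \emph{Infinite variance:} $\Phi$ is unbounded and regularly varying with index $2-\alpha$, for some $\alpha\in(1,2]$.
\end{itemize}
Together they cover all laws of the grain volume in the domain of attraction of a stable law of index larger than one \cite[Section XVII.5]{Feller}. Under (I), we choose $b_R\to\infty$ with $R^d\Phi(b_R)\sim b_R^2$, and set $\delta_R=b_R/R^d$. Thus
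$$
\delta_R=R^{-\mu+o(1)},\qquad\text{where}\quad \mu:=d\,(1-1/\alpha).
$$
The $\alpha$-stable white noise $M_\alpha$ is defined by $\log\E\, e^{i\int f\,dM_\alpha}=\int\Psi_\alpha(f)$, where
$$
\Psi_2(t)=-\frac{t^2}2,\qquad \Psi_\alpha(t)=(2-\alpha)\int_0^\infty(e^{its}-1-its)\,\frac{ds}{s^{1+\alpha}}\quad(\alpha<2).
$$

\subsection{Effective matrices of a finite sample}

The Dirichlet and Neumann matrices of the sample $B_R$ are defined by
$$
p\cdot\AD p=\min_{v\in H^1_0(B_R)}\fint_{B_R}(p+\nabla v)\cdot\cA(p+\nabla v),\qquad
p\cdot(\AN)^{-1}p=\max_{v\in H^1(B_R)}\fint_{B_R}2p\cdot\nabla v-\nabla v\cdot\cA\nabla v .
$$
Both belong to $\cM$, and $\AN\le\AD$. Note that $|B|\,p\cdot\AD p=\cE^R(p\cdot x,0)$ when $D=B$.

We also recall the construction of \cite{CELSX}. Let $V_0$ be the space of functions $v$ with $\nabla v\in L^2(\R^d)^d$ and $\int_Bv=0$. For $\mathbb B\in L^\infty(B,\cM)$ and $A\in\cM$, the embedded corrector problem defines a symmetric matrix $G^{\mathbb B}(A)$ by
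\begin{equation}\label{eq:G}
|B|\,p\cdot G^{\mathbb B}(A)p=\min_{v\in V_0}\int_B(p+\nabla v)\cdot\mathbb B(p+\nabla v)+\int_{\R^d\setminus B}\nabla v\cdot A\nabla v-2Ap\cdot\int_B\nabla v .
\end{equation}
Write $G^R=G^{\cA(R\,\cdot)}$. The \emph{averaged} matrix is $A_2^R=G^R(A_1^R)$, where $A_1^R$ maximizes $\Tr\, G^R$ on $\cM$. A \emph{self-consistent} matrix is any $A_3^R\in\cM$ with $G^R(A_3^R)=A_3^R$. Our statements about $A_3^R$ apply to every such solution.

\section{Limit laws}\label{sec:results}

\subsection{The effect of one grain}

We pass to microscopic variables, and set
$$
D_R=RD,\qquad u=R\,u^R(\cdot/R),\qquad F_R=R^d\cE^R .
$$
The field $\nabla u$ is extended by zero outside $D_R$. For a function $F$ of $\eta$, let $\cD_zF$ be the increment of $F$ when the point $z$ is added to $\eta$.

For $A\in\cM$, let $N_A=\fint_{\partial B}\frac{n\otimes n}{n\cdot An}\,dn$. Eshelby's solution \cite{Eshelby}, recalled in Section~\ref{sec:prelim}, gives
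\begin{equation}\label{eq:P}
P:=G^{\Ai}(A^\star)-A^\star=(\Ai-A^\star)\big(I+N_{A^\star}(\Ai-A^\star)\big)^{-1}.
\end{equation}
This matrix is not zero. Indeed, if $A^\star=\Ai$, the bounds $(\E\cA^{-1})^{-1}\le A^\star\le\E\cA$ give both $\Ae\le\Ai$ and $\Ae\ge\Ai$. We set
$$
\pi=\nabla u^\star\cdot P\,\nabla u^\star\ \text{ in }D,\qquad\pi=0\ \text{ outside }D .
$$
The next two lemmas, proved in Sections~\ref{sec:pfgrain} and~\ref{sec:pfmoment}, are the two ingredients described in the introduction.

\begin{lemma}\label{lem:grain}
The quantity
$$
\varepsilon(r,R)=\frac1{R^d\,m(r)}\int_{\R^d}\E\big|\cD_{(x,r)}F_R-m(r)\,\pi(x/R)\big|\,dx
$$
is bounded, and it tends to zero when $r\to\infty$ and $r/R\to0$.
\end{lemma}

\begin{lemma}\label{lem:moment}
Assume (F) or (I). There exists $q>\alpha$ such that, for all $r\ge1$,
$$
\int_{\R^d}\E\Big(\fint_{B_r(x)}|\nabla u|^2\Big)^qdx\le CR^d
\qquad\text{and}\qquad
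\int_{\R^d}\E|\cD_{(x,r)}F_R|^q\,dx\le CR^d\,m(r)^q .
$$
\end{lemma}

\subsection{Infinite variance: stable fluctuations}

Our main result is the following. It is proved in Section~\ref{sec:pfstable}.

\begin{theorem}\label{th:stable}
Assume (I). As $R\to\infty$,
\begin{equation}\label{eq:pathwise}
\E\Big|\cE^R-\E\,\cE^R-\int_D\frac{\chi(R\,\cdot)-\theta}{1-\theta}\ \nabla u^\star\cdot P\,\nabla u^\star\Big|=o(\delta_R).
\end{equation}
Moreover, jointly for any finite family of data $(g,h)$,
$$
\delta_R^{-1}\big(\cE^R-\E\,\cE^R\big)\longrightarrow\int_D\nabla u^\star\cdot P\,\nabla u^\star\,dM_\alpha\quad\text{in law}.
$$
\end{theorem}

By \eqref{eq:polar}, it follows that $\delta_R^{-1}\int_Dh'\cdot\nabla(u^R-\E u^R)$ converges in law to $\int_D\nabla v^\star\cdot P\nabla u^\star\,dM_\alpha$, where $v^\star$ is the homogenized solution with data $(0,h')$. In this sense, $\delta_R^{-1}(u^R-\E u^R)$ converges to the solution of
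$$
-\div(A^\star\nabla U)=\div\big(M_\alpha\,P\,\nabla u^\star\big)\ \text{ in }D,\qquad U=0\ \text{ on }\partial D .
$$
The limit is determined by $A^\star$, $\Ai$ and $\alpha$. No further effective tensor has to be computed, in contrast with the short-range theory \cite{GM,DGO}.

\subsection{Finite variance: Gaussian fluctuations}

The next result is proved in Section~\ref{sec:pfgauss}.

\begin{theorem}\label{th:gauss}
Assume (F). There is a Gaussian white noise $W$ with values in symmetric matrices, whose law depends only on the medium, such that, jointly for any finite family of data,
$$
R^{d/2}\big(\cE^R-\E\,\cE^R\big)\longrightarrow\int_D\nabla u^\star\otimes\nabla u^\star:dW\quad\text{in law},
$$
with convergence of the variances. Conversely, if $\nu$ is any measure as in Section~\ref{sec:setting} with $\int m^2d\nu=\infty$, and if $\pi\not\equiv0$, then $R^d\,\Var\,\cE^R\to\infty$.
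\end{theorem}

\subsection{The error of the effective matrices}

The preceding theorems are centered at the expectation. We now compare with $A^\star$ itself. Let $\theta^R=\fint_{B_R}\chi$.

\begin{theorem}\label{th:rve}
Let $A^R$ be any of the matrices $\AD$, $\AN$, $A_2^R$, $A_3^R$. Under (F), $\E|A^R-A^\star|\le C/R$. Under (I),
\begin{equation}\label{eq:rve}
\E\Big|A^R-A^\star-\frac{\theta^R-\theta}{1-\theta}\,P\Big|\le\frac CR+o(\delta_R).
\end{equation}
If in addition $R\,\delta_R\to\infty$, which holds whenever $d=2$ or $\alpha<d/(d-1)$, then
$$
\delta_R^{-1}(A^R-A^\star)\longrightarrow\frac{M_\alpha(B)}{|B|}\,P\quad\text{in law}.
$$
\end{theorem}

When the law of the radii is unknown, no other use of the sample improves on the rate $\delta_R$.

\begin{proposition}\label{prop:minimax}
Assume (I) with $\alpha<2$, and assume that $\Ai-\Ae$ is positive or negative definite. There is $c>0$ with the following property for all large $R$. For every measurable function $\widehat A$ of $\cA|_{B_R}$, there is a measure $\nu'$, equal to $\nu$ or to the restriction of $\nu$ to a bounded interval, such that
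$$
\P_{\nu'}\big(|\widehat A-A^\star(\nu')|\ge c\,\delta_R\big)\ge1/3 .
$$
\end{proposition}

These two results are proved in Sections~\ref{sec:pfrve} and~\ref{sec:pfminimax}.

\begin{remark}
If $\theta$ is known and $R\delta_R\to\infty$, the leading error can be removed. Let $P^R$ be given by \eqref{eq:P} with $\AD$ in place of $A^\star$. By Theorem~\ref{th:rve}, the matrix $A^R-\frac{\theta^R-\theta}{1-\theta}P^R$ differs from $A^\star$ by $o(\delta_R)$ in probability.
\end{remark}

\begin{remark}
The term $C/R$ comes from the boundary of the sample, as in the short-range case \cite{BFJR}. We do not identify it, so when $\delta_R=O(1/R)$, Theorem~\ref{th:rve} gives only an upper bound on the error. The proofs also use the independence of the grains, and they do not cover models in which overlaps are forbidden.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary results}\label{sec:prelim}

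\paragraph{Poisson functionals.} For integrable $F$ and $1\le s\le2$, the $s$-Poincar\'e inequality \cite{Trauthwein} states that
\begin{equation}\label{eq:poincare}
\E|F-\E F|^s\le2\int\E|\cD_zF|^s\,dz .
\end{equation}
For square integrable $F$, the first term of the Fock space expansion \cite[Chapter 18]{LPbook} gives
\begin{equation}\label{eq:chaos}
\Var\,F\ge\int(\E\,\cD_zF)^2\,dz .
\end{equation}

\paragraph{Tails.} Under (I), a dyadic decomposition and Potter's bounds for regularly varying functions give, for large $t$,
\begin{equation}\label{eq:karamata}
\int_{\{m>t\}}m\,d\nu\le C\,\frac{\Phi(t)}t,\qquad
\int_{\{m\le t\}}m^s\,d\nu\le C_s\,t^{s-2}\Phi(t)\quad\text{if }s>\alpha\text{ or }s=2 .
\end{equation}
The first bound also holds under (F). Hence, in both regimes,
\begin{equation}\label{eq:tail}
f(\rho):=\int_{\{r>\rho\}}m\,d\nu\le C_a\,\rho^{-d(a-1)}\qquad\text{for all }a<\alpha\text{ and }\rho\ge1 .
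\end{equation}
A given point is covered by a grain of radius larger than $\rho$ with probability $1-e^{-f(\rho)}\le f(\rho)$.

\paragraph{Media with finite range.} Let $\cA_\rho$ be the medium obtained by deleting the grains of radius larger than $\rho$. A subscript $\rho$ will always refer to this medium. It is independent of the deleted grains, and $\cA_\rho(2\rho\,\cdot)$ has range of dependence one. Let $T_t=e^{t\Delta}$. We use the following results of Armstrong, Kuusi and Mourrat. Part (i) is \cite[Theorem 4.1]{AKM}, see also \cite{GO2}. Part (ii) combines the interior and boundary Lipschitz estimates of \cite[Theorem 3.3 and Section 3.5]{AKM}.

\begin{theorem}\label{th:akm}
Let $\mathbb B$ be a stationary field with values in $\cM$ and range of dependence one. The following holds for all $k\ge1$, with constants depending only on $k,d,\lambda,\Lambda$ and $D$.

(i) For $\ell\ge1$, the correctors of $\mathbb B$ satisfy $\|T_{\ell^2}(\nabla w_p,J_p)\|_{L^k(\P)}\le C_k|p|\,\ell^{-d/2}$.

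(ii) For $L\ge1$ and $x\in D_L$, there is a random variable $X\ge1$, with $\E X^k\le C_k$, having the following property. Let $X\le\ell\le\ell'\le L$, and let $v\in H^1(D_L)$ satisfy $\div(\mathbb B\nabla v)=0$ in $D_L\cap B_{\ell'}(x)$ and $v=Lg(\cdot/L)$ on $\partial D_L$. Then
$$
\ell^{-d}\int_{D_L\cap B_\ell(x)}|\nabla v|^2\le C\Big(\ell'^{-d}\int_{D_L\cap B_{\ell'}(x)}|\nabla v|^2+\|g\|_{C^2}^2\Big).
$$
\end{theorem}

\paragraph{Meyers estimates.} Meyers' higher integrability estimate \cite{Meyers}, in its local form up to the boundary, and H\"older's inequality provide $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:meyers}
\int_{B_1(x)}|\nabla u|^2\le C\ell^{\gamma d}\Big(1+\ell^{-d}\int_{B_\ell(x)}|\nabla u|^2\Big),\qquad x\in D_R,\quad 2\le\ell\le R .
\end{equation}
This holds for every coefficient field with values in $\cM$.

We also need a stationary version. There is $s_0\in(1,2)$ with the following property. Let $\mathbb B,Y,K$ be jointly stationary fields, with $\mathbb B\in\cM$ and $Y,K\in L^2(\P)$. If $Y$ is a gradient of mean zero and $\div(\mathbb BY+K)=0$, then
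\begin{equation}\label{eq:meyers2}
\E|Y|^s\le C\,\E|K|^s,\qquad s_0\le s\le2 .
\end{equation}
Indeed, let $\Pi$ be the orthogonal projection onto stationary gradients of mean zero. It is bounded on $L^{3/2}(\P)$, by transference of the Riesz transforms \cite{CW}. By interpolation, its norm on $L^s(\P)$ tends to one as $s\to2$. Since $Y=\Pi[(I-\mathbb B/\Lambda)Y-K/\Lambda]$ and $|I-\mathbb B/\Lambda|\le1-\lambda/\Lambda$, the first term can be absorbed.

\paragraph{Eshelby's solution.} Let $A\in\cM$ and $\xi\in\R^d$. The solution $v_\xi\in V_0$ of $\div(A\nabla v_\xi-1_BN_A^{-1}\xi)=0$ satisfies $\nabla v_\xi=\xi$ in $B$ \cite{Eshelby,Milton}. Consequently
$$
\int_{\R^d\setminus B}\nabla v_\xi\cdot A\nabla v=(N_A^{-1}-A)\xi\cdot\int_B\nabla v\qquad\text{for all }v\in V_0 .
$$
Thus $v_\xi$ minimizes the exterior energy among all $v$ with $\fint_B\nabla v=\xi$. For a constant matrix $A'\in\cM$, this and Jensen's inequality turn \eqref{eq:G} into
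\begin{equation}\label{eq:eshelby}
p\cdot\big(G^{A'}(A)-A\big)p=\min_{\xi\in\R^d}\Big[(p+\xi)\cdot(A'-A)(p+\xi)+\xi\cdot N_A^{-1}\xi\Big].
\end{equation}
The minimizer is given by $p+\xi=(I+N_A(A'-A))^{-1}p$, which proves \eqref{eq:P}.

\subsection{Proof of Lemma~\ref{lem:grain}}\label{sec:pfgrain}

Let $z=(x,r)$, and let $\cA^z$ be equal to $\Ai$ in $B_r(x)$ and to $\cA$ elsewhere. For an open set $O$ and a field $U$, define
$$
Q_z^O(U)=\inf_{w\in C_c^\infty(O)}\int_O(\cA^z-\cA)U\cdot(U+2\nabla w)+\nabla w\cdot\cA^z\nabla w .
$$
This is a quadratic form in $U$. Expanding the new energy around $u$, we find
\begin{equation}\label{eq:Q}
\cD_zF_R=Q_z^{D_R}(\nabla u),\qquad\text{and}\qquad|Q_z^O(U)|\le C\int_{B_r(x)\cap O}|U|^2 .
\end{equation}
In particular $|Q_z^O(U)-Q_z^O(U')|\le C\|U-U'\|\,\|U+U'\|$, with norms in $L^2(B_r(x)\cap O)$. Since $\int|\nabla u|^2\le CR^d$, Fubini's theorem shows that $\varepsilon$ is bounded.

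\medskip

\noindent{\bf Step 1: a grain in the stationary field.} Let $r_n\to\infty$, $K_n\to\infty$ and $O_n\supset B_{K_nr_n}$. We claim that
\begin{equation}\label{eq:step1}
m(r_n)^{-1}\,Q^{O_n}_{(0,r_n)}(E_p)\longrightarrow p\cdot Pp\qquad\text{in }L^1(\P).
\end{equation}
Rescale by $r_n$. Let $\cA_n=\cA(r_n\cdot)$ and $U_n=E_p(r_n\cdot)$, and let $\cA_n'$ equal $\Ai$ in $B$ and $\cA_n$ elsewhere. Let $\nabla w_n$ be the minimizing gradient, extended by zero. The left-hand side of \eqref{eq:step1} equals
\begin{equation}\label{eq:divcurl}
\fint_BU_n\cdot\cA_n'(U_n+\nabla w_n)-\cA_nU_n\cdot(U_n+\nabla w_n).
\end{equation}
By the ergodic theorem, almost surely, $U_n\rightharpoonup p$ and $\cA_nU_n\rightharpoonup A^\star p$ in $L^2_{\rm loc}$, and $|U_n|^2$ is locally equi-integrable. Moreover, $\nabla w_n$ is bounded in $L^2(\R^d)$, and $\cA_n'(U_n+\nabla w_n)$ is divergence free in $B_{K_n}$.

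Let $\nabla w$ be the weak limit of a subsequence. In $B$, the flux $\cA_n'(U_n+\nabla w_n)$ converges weakly to $\Ai(p+\nabla w)$. Outside $B$, it converges weakly to $A^\star(p+\nabla w)$, by the convergence of arbitrary solutions under $G$-convergence \cite[Theorem 5.2]{JKO}. As in \cite[Lemma 3.1]{CELSX}, $w$ is therefore the embedded corrector of $\Ai$ in $A^\star$. Hence $p+\nabla w=(I+N_{A^\star}(\Ai-A^\star))^{-1}p$ in $B$.

Each product in \eqref{eq:divcurl} pairs a gradient with a divergence-free field, so it converges in distributions by the div-curl lemma. Each is also locally equi-integrable, so it may be tested against $1_B$. The limit of \eqref{eq:divcurl} is thus $\fint_Bp\cdot(\Ai-A^\star)(p+\nabla w)=p\cdot Pp$, almost surely. The quantity \eqref{eq:divcurl} is bounded by $C\fint_B|U_n|^2$, which converges in $L^1(\P)$. This proves \eqref{eq:step1}. Both sides are quadratic in $p$, so the convergence is uniform for bounded $p$.

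\medskip

\noindent{\bf Step 2: conclusion.} Let $r\le R$ and $\xi_R(x)=\nabla u^\star(x/R)$. Let $I$ be the set of points of $D_R$ at distance at least $\sqrt{rR}$ from $\partial D_R$. By \eqref{eq:corr} and the smoothness of $u^\star$,
$$
\int_I\E\int_{B_r(x)}|\nabla u-E_{\xi_R(x)}|^2\,dx\le CR^dm(r)\big(o_R+(r/R)^2\big).
$$
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:bulk}
\int_I\E\big|\cD_zF_R-Q_z^{D_R}(E_{\xi_R(x)})\big|\,dx\le CR^dm(r)\big(o_R^{1/2}+r/R\big).
\end{equation}
For $x\notin I$, the set $B_r(x)\cap D_R$ lies within distance $2\sqrt{rR}$ of $\partial D_R$. By \eqref{eq:Q} and \eqref{eq:corr},
\begin{equation}\label{eq:layer}
\int_{\R^d\setminus I}\Big(\E|\cD_zF_R|+m(r)|\pi(x/R)|\Big)dx\le CR^dm(r)\big(o_R+\sqrt{r/R}\big).
\end{equation}
Finally, by Step 1 and stationarity, $\E|Q_z^{D_R}(E_{\xi_R(x)})/m(r)-\pi(x/R)|$ tends to zero uniformly for $x\in I$, when $r\to\infty$ and $r/R\to0$. \qed

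\subsection{Proof of Lemma~\ref{lem:moment}}\label{sec:pfmoment}

The second bound follows from the first one and \eqref{eq:Q}. For $\varphi\ge0$ we have $\fint_{B_r(x)}\varphi\le C\fint_{B_{2r}(x)}\fint_{B_1(y)}\varphi\,dy$. By Jensen's inequality, it therefore suffices to prove the first bound for $r=1$.

\medskip

\noindent{\bf Step 1: a pointwise bound for truncated media.} We show that, for $\rho\ge1$ and $x\in\R^d$,
\begin{equation}\label{eq:sup}
\int_{B_1(x)}|\nabla u_\rho|^2\le\rho^{\gamma d}\,Y,\qquad\text{where }\E Y^k\le C_k\text{ for all }k .
\end{equation}
By a covering argument, we may assume that $x\in D_R$. If $2\rho\ge R$, the claim follows from \eqref{eq:meyers} with $\ell=R$. Otherwise, apply Theorem~\ref{th:akm}(ii) to $\cA_\rho(2\rho\,\cdot)$ at the point $x/(2\rho)$, with $L=R/(2\rho)$, and put $\ell_j=2^{j+1}\rho X$ for $j\ge0$.

Suppose that $\ell_0\le R$. Write $u_\rho=v_{-1}+\sum_{j\ge0}v_j$, where $v_{-1}$ is the solution with data $(g,0)$. For $j\ge0$, the function $v_j$ has zero boundary values, and its source field is $h(\cdot/R)-h(x/R)$ restricted to $B_{\ell_0}(x)$ if $j=0$, and to $B_{\ell_j}(x)\setminus B_{\ell_{j-1}}(x)$ if $j\ge1$. Only indices with $\ell_j\le CR$ occur.

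For $j\ge0$, the energy estimate gives $\int|\nabla v_j|^2\le C(\ell_j/R)^2\ell_j^d$. For $j\ge1$, the function $v_j$ solves the homogeneous equation in $D_R\cap B_{\ell_{j-1}}(x)$. Theorem~\ref{th:akm}(ii) therefore yields
$$
\ell_0^{-d}\int_{B_{\ell_0}(x)}|\nabla v_j|^2\le C(\ell_j/R)^2\quad(j\ge0),\qquad\ell_0^{-d}\int_{B_{\ell_0}(x)}|\nabla v_{-1}|^2\le C .
$$
Summing the square roots, we obtain $\ell^{-d}\int_{B_\ell(x)}|\nabla u_\rho|^2\le C$ for $\ell=\ell_0$. If $\ell_0>R$, the same bound holds for $\ell=R$ by the energy estimate. In both cases, \eqref{eq:meyers} gives \eqref{eq:sup} with $Y=CX^d$.

\medskip

\noindent{\bf Step 2: one dyadic class of radii.} Let $Z_\rho(x)=\fint_{B_1(x)}|\nabla(u_{2\rho}-u_\rho)|^2$. The difference $u_{2\rho}-u_\rho\in H^1_0(D_R)$ satisfies
$$
-\div\big(\cA_{2\rho}\nabla(u_{2\rho}-u_\rho)\big)=\div\big((\cA_{2\rho}-\cA_\rho)\nabla u_\rho\big).
$$
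The field $\cA_{2\rho}-\cA_\rho$ is supported in the grains of radius larger than $\rho$, and these are independent of $u_\rho$. Hence
$$
\int\E Z_\rho\,dx\le Cf(\rho)\,\E\int|\nabla u_\rho|^2\le CR^df(\rho).
$$
By Step 1, we also have $Z_\rho(x)\le\rho^{\gamma d}Y$ for some $Y$ with bounded moments of all orders. Let $\epsilon>0$ and $q>1$. Distinguishing the events $Y\le\rho^\epsilon$ and $Y>\rho^\epsilon$, we get
$$
\E Z_\rho^q\le\rho^{(\gamma d+\epsilon)(q-1)}\,\E Z_\rho+C\rho^{-1}.
$$
The function $Z_\rho$ vanishes outside a set of volume $CR^d$. By \eqref{eq:tail}, for every $a<\alpha$,
\begin{equation}\label{eq:key}
\int\E Z_\rho^q\,dx\le CR^d\Big(\rho^{(\gamma d+\epsilon)(q-1)-d(a-1)}+\rho^{-1}\Big).
\end{equation}

\noindent{\bf Step 3: summation.} For $q=a=\alpha$ and $\epsilon=0$, the first exponent in \eqref{eq:key} equals $-(1-\gamma)d(\alpha-1)<0$. It thus remains negative for some $q>\alpha$, $a<\alpha$ and $\epsilon>0$. Almost surely, only finitely many grains meet $D_R$, so that
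$$
u=u_1+\sum_{\rho=1,2,4,\dots}(u_{2\rho}-u_\rho).
$$
We apply the triangle inequality for the norm $U\mapsto\big(\int\E(\fint_{B_1(x)}|U|^2)^q\,dx\big)^{1/(2q)}$. The first term is bounded by \eqref{eq:sup}, and the others by a geometric series, thanks to \eqref{eq:key}. \qed

\subsection{Proof of Theorem~\ref{th:stable}}\label{sec:pfstable}

We compare $F_R$ with
$$
S_R=\sum_{(x,r)\in\eta}m(r)\,\pi(x/R)\qquad\text{and}\qquad F_R'=\frac1{1-\theta}\int\chi\,\pi(\cdot/R).
$$

\noindent{\bf Step 1: reduction to $S_R$.} Let $H=F_R-S_R$ and $b=b_R$. We prove that
\begin{equation}\label{eq:H}
\E|H-\E H|=o(b).
\end{equation}
Let $q$ be given by Lemma~\ref{lem:moment}. Choose $s\in(\alpha,\min(q,2))$ if $\alpha<2$, and $s=2$ if $\alpha=2$. Then $R^d=o(b^s)$. We have $\cD_zS_R=m(r)\pi(x/R)$. Interpolating between Lemmas~\ref{lem:grain} and~\ref{lem:moment}, we find $\vartheta>0$ such that
$$
\int\E|\cD_zH|\,dx=R^dm(r)\,\varepsilon(r,R),\qquad\int\E|\cD_zH|^s\,dx\le CR^dm(r)^s\,\varepsilon(r,R)^\vartheta .
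$$
Let $\eta^>$ be the set of grains of volume larger than $b$. We apply \eqref{eq:poincare} with exponent $s$ to $H$, conditionally on $\eta^>$, and with exponent one to $\E[H|\eta^>]$. This gives
\begin{equation}\label{eq:split}
\E|H-\E H|\le C\Big(R^d\int_{\{m\le b\}}m^s\varepsilon^\vartheta\,d\nu\Big)^{1/s}+2R^d\int_{\{m>b\}}m\,\varepsilon\,d\nu .
\end{equation}

Fix $\epsilon>0$. By Lemma~\ref{lem:grain}, there are $t_0,\tau>0$ such that $\varepsilon(r,R)\le\epsilon$ whenever $t_0\le m(r)\le\tau R^d$. For large $R$ we have $t_0\le b\le\tau R^d$. Using \eqref{eq:karamata} and $R^d\Phi(b)\sim b^2$, we obtain
$$
R^d\int_{\{m\le b\}}m^s\varepsilon^\vartheta\,d\nu\le Ct_0^sR^d+C\epsilon^\vartheta b^s,\qquad
R^d\int_{\{m>b\}}m\,\varepsilon\,d\nu\le C\epsilon\,b+Cb\,\frac{\Phi(\tau R^d)/(\tau R^d)}{\Phi(b)/b}.
$$
The last quotient tends to zero, because $\Phi(t)/t$ is regularly varying with negative index and $b=o(R^d)$. Since $\epsilon$ is arbitrary, \eqref{eq:H} follows from \eqref{eq:split}.

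\medskip

\noindent{\bf Step 2: the volume fraction.} We have
$$
\cD_zF_R'=\int_{B_r(x)}\frac{1-\chi}{1-\theta}\,\pi(\cdot/R).
$$
By the mean ergodic theorem and the continuity of translations in $L^1(\R^d)$, the functional $F_R'$ satisfies the conclusion of Lemma~\ref{lem:grain}. By Young's inequality, it satisfies the second bound of Lemma~\ref{lem:moment}. Step 1 therefore applies to $F_R'-S_R$ as well. Subtracting the two estimates and dividing by $R^d$ gives \eqref{eq:pathwise}.

\medskip

\noindent{\bf Step 3: the limit law.} The exponential formula for Poisson sums gives
$$
\log\E\,e^{it(S_R-\E S_R)/b}=\int_D\Psi^R(t\pi),\qquad\Psi^R(t)=R^d\int\Big(e^{itm/b}-1-\frac{itm}b\Big)d\nu .
$$
By the classical limit theorem for sums of independent variables \cite[Section XVII.5]{Feller}, $\Psi^R\to\Psi_\alpha$ locally uniformly. Together with \eqref{eq:H}, this proves the convergence in law. Joint convergence follows because $S_R$ is linear in $\pi$. \qed

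\subsection{Proof of Theorem~\ref{th:gauss}}\label{sec:pfgauss}

We use a martingale with asymptotically stationary increments, as was done for lattice models in \cite{BSW}. Assume (F), so that Lemma~\ref{lem:moment} holds with some $q>2$.

\medskip

\noindent{\bf Step 1: stationary approximation of the increments.} Define a symmetric random matrix $\mathsf Q_z$ by $p\cdot\mathsf Q_zp=Q_z^{\R^d}(E_p)$. It is stationary in $x$. The form $Q_z^O$ decreases as $O$ increases. For fixed $r$, dominated convergence thus gives $Q_z^O(E_p)\to p\cdot\mathsf Q_zp$ in $L^1(\P)$ when $O\supset B_K(x)$ and $K\to\infty$.

Extend $\xi_R$ by zero outside $D_R$, and set $\Delta_z=\cD_zF_R-\xi_R(x)\cdot\mathsf Q_z\xi_R(x)$. By \eqref{eq:bulk} and \eqref{eq:layer},
$$
R^{-d}\int\E|\Delta_z|\,dx\longrightarrow0\qquad\text{for each fixed }r .
$$
Apply this to affine $g$ and $h=0$. Lemma~\ref{lem:moment} and Fatou's lemma then give $\E|\mathsf Q_z|^q\le Cm(r)^q$. For general data, it follows by interpolation that $R^{-d}\int\E|\Delta_z|^2dx$ tends to zero and is bounded by $Cm(r)^2$. By (F) and dominated convergence,
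\begin{equation}\label{eq:L2}
R^{-d}\int\E|\Delta_z|^2\,dz\longrightarrow0 .
\end{equation}

\noindent{\bf Step 2: the martingale.} Give each grain an independent uniform arrival time $t\in[0,1]$. Let $(\mathcal F_t)$ be the resulting filtration and $\hat\eta$ the compensated Poisson measure. The martingale representation of \cite{LP} reads
$$
F_R-\E F_R=\int\E[\cD_zF_R\,|\,\mathcal F_{t-}]\ \hat\eta(dz,dt).
$$
Put $\mathsf Y(x,r,t)=\E[\mathsf Q_z|\mathcal F_{t-}]$. By \eqref{eq:L2} and the It\^o isometry, $R^{-d/2}(F_R-\E F_R)$ differs by $o(1)$ in $L^2(\P)$ from the terminal value of the martingale
$$
R^{-d/2}\int\xi_R(x)\cdot\mathsf Y(x,r,t)\,\xi_R(x)\ \hat\eta(dz,dt).
$$
The field $x\mapsto\iint\mathsf Y\otimes\mathsf Y\,\nu(dr)\,dt$ is stationary and integrable. Let $\Sigma$ be its mean. By the ergodic theorem, the predictable quadratic variation at time one converges in $L^1(\P)$ to $\int_D\Sigma:(\nabla u^\star)^{\otimes4}$. The Lindeberg condition holds because, for every $\epsilon>0$,
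$$
\E\iint|\mathsf Y|^2\,1_{\{|\mathsf Y|>\epsilon R^{d/2}\}}\,\nu(dr)\,dt\longrightarrow0 .
$$
The martingale central limit theorem \cite[Section VIII.3]{JS} gives the result, with $W$ of covariance $\Sigma$. The isometry gives the convergence of the variances. The same argument applies to linear combinations of energies.

\medskip

\noindent{\bf Step 3: the converse.} Lemma~\ref{lem:grain} uses neither (F) nor (I). If $\pi\not\equiv0$, it provides $t_0,\tau>0$ such that
$$
\int_{D_R}|\E\,\cD_zF_R|\,dx\ge\tfrac12R^dm(r)\int_D|\pi|\qquad\text{whenever }t_0\le m(r)\le\tau R^d .
$$
By \eqref{eq:chaos} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:varlow}
R^d\,\Var\,\cE^R\ge c\,\big(\Phi(\tau R^d)-\Phi(t_0)\big).
\end{equation}
The right-hand side diverges if $\int m^2d\nu=\infty$. \qed

\subsection{Proof of Theorem~\ref{th:rve}}\label{sec:pfrve}

We prove that, for some $\kappa>0$,
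\begin{gather}
|A^R-\AD|\le\Tr(\AD-\AN),\label{eq:sandwich}\\
\E\,\Tr(\AD-\AN)+|\E\AD-A^\star|\le C\big(R^{-1}+R^{-\mu-\kappa}\big).\label{eq:gap}
\end{gather}
The theorem then follows from Theorems~\ref{th:stable} and~\ref{th:gauss} with $D=B$, $g=p\cdot x$ and $h=0$. Indeed, $R^{-\mu-\kappa}=o(\delta_R)$ under (I), and $\mu=d/2\ge1$ under (F).

\medskip

\noindent{\bf Step 1: proof of \eqref{eq:sandwich}.} Consider \eqref{eq:G} with $\mathbb B=\cA(R\,\cdot)$. If $\fint_B\nabla v=\xi$, the interior term is at least $|B|(p+\xi)\cdot\AN(p+\xi)$, and the exterior term is at least that of $v_\xi$. Conversely, we may test with $v_\xi$ plus the Dirichlet minimizer of slope $p+\xi$. Hence, for all $A\in\cM$,
$$
G^{\AN}(A)\le G^R(A)\le G^{\AD}(A)\le\AD,
$$
where the last inequality follows by testing with $v=0$. In particular $A_2^R\le\AD$ and $A_3^R\le\AD$.

By the definition of $A_1^R$, we have $\Tr A_2^R\ge\Tr\, G^R(\AN)\ge\Tr\, G^{\AN}(\AN)=\Tr\AN$. For the self-consistent matrix we have $G^{\AN}(A_3^R)\le A_3^R$. By \eqref{eq:eshelby}, it follows that $(p+\xi)\cdot(\AN-A_3^R)(p+\xi)\le0$ for the minimizer $\xi$. As $p$ varies, $p+\xi$ ranges over $\R^d$, so $\AN\le A_3^R$. In all cases, $\AD-A^R$ is nonnegative with trace at most $\Tr(\AD-\AN)$. This proves \eqref{eq:sandwich}.

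\medskip

\noindent{\bf Step 2: averages of the corrector.} Fix a unit vector $p$, let $\Xi=(\nabla w_p,J_p)$, and write $\|\cdot\|_s$ for the norm of $L^s(\P)$. We claim that, for some $\kappa>0$,
\begin{equation}\label{eq:avg}
\|T_{\ell^2}\Xi\|_2\le C\ell^{-(\mu+\kappa)/2}\qquad\text{for all }\ell>0 .
\end{equation}
Only large $\ell$ matter. Let $\epsilon>0$ be small. For $\rho<\rho'\le\infty$, apply \eqref{eq:meyers2} with
$$
\mathbb B=\cA_{\rho'},\qquad Y=E_{p,\rho'}-E_{p,\rho},\qquad K=(\cA_{\rho'}-\cA_\rho)E_{p,\rho}.
$$
By independence, $\E|K|^s\le Cf(\rho)$. The difference of the fluxes is $\mathbb BY+K$. Hence, by \eqref{eq:tail},
\begin{equation}\label{eq:trunc}
\E|\Xi_{\rho'}-\Xi_\rho|^s\le C\rho^{-d(\alpha-1)+\epsilon^2},\qquad s_0\le s\le2 .
\end{equation}
Theorem~\ref{th:akm}(i) gives, after rescaling,
\begin{equation}\label{eq:fr}
\|T_{\ell^2}\Xi_\rho\|_4\le C(\rho/\ell)^{d/2},\qquad\ell\ge2\rho .
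\end{equation}
Take $\rho_\pm=\ell^{1/\alpha\pm\epsilon}$. Then
$$
\|T_{\ell^2}\Xi_{\rho_-}\|_2^2\le C\ell^{-\mu-d\epsilon},\qquad\|\Xi-\Xi_{\rho_+}\|_2^2\le C\ell^{-\mu-d(\alpha-1)\epsilon+O(\epsilon^2)} .
$$
It remains to bound $Z=T_{\ell^2}(\Xi_{\rho_+}-\Xi_{\rho_-})$. By \eqref{eq:trunc} and \eqref{eq:fr},
$$
\|Z\|_{s_0}\le C\ell^{-\mu/s_0+O(\epsilon)},\qquad\|Z\|_4\le C\ell^{-\mu/2+O(\epsilon)} .
$$
Define $\vartheta\in(0,1)$ by $\frac12=\frac{1-\vartheta}{s_0}+\frac\vartheta4$. Interpolation gives $\|Z\|_2\le C\ell^{-\mu/2-\mu\vartheta/4+O(\epsilon)}$. This proves \eqref{eq:avg} for small $\epsilon$. Decreasing $\kappa$ if necessary, we assume that $\mu+\kappa\ne1$.

\medskip

\noindent{\bf Step 3: cutting off the corrector.} Let $\ell_j=2^j$ for $0\le j\le n$, where $2^n\le R<2^{n+1}$. Let $t_j=\ell_j^2$ and $t_{-1}=0$. Define stationary fields, respectively scalar and skew-symmetric, by
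$$
\phi^j=-\int_{t_{j-1}}^{t_j}\div\,T_t\nabla w_p\,dt,\qquad
\sigma^j_{ik}=-\int_{t_{j-1}}^{t_j}\big(\partial_kT_t(J_p)_i-\partial_iT_t(J_p)_k\big)\,dt .
$$
Since $\nabla w_p$ is curl free and $J_p$ is divergence free, we have $(\nabla\phi^j,\div\,\sigma^j)=(T_{t_{j-1}}-T_{t_j})\Xi$. Moreover $\|\nabla T_t\Xi\|_2\le Ct^{-1/2}\|T_{t/2}\Xi\|_2$. By \eqref{eq:avg},
$$
\ell_j^{-1}\|(\phi^j,\sigma^j)\|_2+\|(\nabla\phi^j,\div\,\sigma^j)\|_2\le C\ell_j^{-(\mu+\kappa)/2}.
$$
Choose $\zeta_j\in C_c^\infty(B_R,[0,1])$, equal to one on $B_{R-\ell_j}$, with $|\nabla\zeta_j|\le C/\ell_j$. Set
$$
\psi=\sum_{j=0}^n\zeta_j\phi^j\in H_0^1(B_R),\qquad\widetilde J=\sum_{j=0}^n\div(\zeta_j\sigma^j).
$$
The field $\widetilde J$ is divergence free and compactly supported in $B_R$, so it is orthogonal to all gradients on $B_R$. The difference $\Xi-(\nabla\psi,\widetilde J)$ is the sum of $T_{t_n}\Xi$ and of $n+1$ terms, the $j$-th of which is supported in $B_R\setminus B_{R-\ell_j}$. By stationarity and the triangle inequality,
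\begin{equation}\label{eq:cut}
\E\fint_{B_R}\big|\Xi-(\nabla\psi,\widetilde J)\big|^2\le C\Big(\sum_{j=0}^n(\ell_j/R)^{1/2}\,\ell_j^{-(\mu+\kappa)/2}\Big)^2\le C\big(R^{-1}+R^{-\mu-\kappa}\big).
\end{equation}

\noindent{\bf Step 4: proof of \eqref{eq:gap}.} Let $\bar p=A^\star p$. Following \cite{AKM}, consider the duality gap
$$
\Gamma=p\cdot\AD p+\bar p\cdot(\AN)^{-1}\bar p-2p\cdot\bar p .
$$
Put $U=p+\nabla\psi$ and $J=\bar p+\widetilde J$. The orthogonality of $\widetilde J$ to gradients gives
$$
p\cdot\AD p\le\fint_{B_R}U\cdot\cA U,\qquad\bar p\cdot(\AN)^{-1}\bar p\le\fint_{B_R}J\cdot\cA^{-1}J,\qquad p\cdot\bar p=\fint_{B_R}U\cdot J .
$$
Hence $\Gamma\le C\fint_{B_R}|\cA U-J|^2$. Since $\cA E_p=\bar p+J_p$, estimate \eqref{eq:cut} yields $\E\Gamma\le C(R^{-1}+R^{-\mu-\kappa})$.

Completing the square shows that $p\cdot(\AD-\AN)p\le\Gamma$. By convexity and $\div(\cA E_p)=0$, and by the definition of $\AN$,
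$$
p\cdot\AD p\ge\fint_{B_R}2p\cdot\cA E_p-E_p\cdot\cA E_p,\qquad
\bar p\cdot(\AN)^{-1}\bar p\ge\fint_{B_R}2\bar p\cdot E_p-E_p\cdot\cA E_p .
$$
Both right-hand sides have expectation $p\cdot A^\star p$. Therefore $0\le p\cdot(\E\AD-A^\star)p\le\E\Gamma$, and \eqref{eq:gap} follows. \qed

\subsection{Proof of Proposition~\ref{prop:minimax}}\label{sec:pfminimax}

Define $\rho$ by $m(\rho)=Kb_R$, where $K$ is a large constant. Since $\alpha<2$, Karamata's theorem \cite[Section VIII.9]{Feller} gives
$$
R^d\,\nu(r>\rho)\to\frac{2-\alpha}\alpha K^{-\alpha},\qquad f(\rho)\sim\frac{2-\alpha}{\alpha-1}K^{1-\alpha}\,\delta_R .
$$
The mean number of grains of radius larger than $\rho$ that meet $B_R$ is at most $C(R^d\nu(r>\rho)+f(\rho))$. We can thus fix $K$ so that, for large $R$, the fields $\cA$ and $\cA_\rho$ coincide on $B_R$ with probability at least $2/3$. On this event, $\widehat A$ takes the same value for both media. It therefore suffices to show that $|A^\star-A^\star_\rho|\ge cf(\rho)$.

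Fix a unit vector $p$, and let $U=E_{p,\rho}$. The dual and primal variational principles for $A^\star$ give
$$
\E\big[\cA_\rho U\cdot(\cA_\rho^{-1}-\cA^{-1})\cA_\rho U\big]\le p\cdot(A^\star-A^\star_\rho)p\le\E\big[U\cdot(\cA-\cA_\rho)U\big].
$$
We use the left inequality if $\Ai>\Ae$, and the right one if $\Ai<\Ae$. By independence,
$$
|A^\star-A_\rho^\star|\ge c\,\E\big[(\chi-\chi_\rho)|U|^2\big]=c\,\big(1-e^{-f(\rho)}\big)\,\E\big[(1-\chi_\rho)|U|^2\big].
$$
By \eqref{eq:trunc}, the last expectation tends to $\E[(1-\chi)|E_p|^2]$. If this limit were zero, then $\Ai E_p=\cA E_p$ would be divergence free. This would force $E_p\equiv p$, and the limit would equal $1-\theta>0$, a contradiction. \qed

\section{Two special cases}\label{sec:special}

\subsection{Dimension one}

Although we assumed $d\ge2$, the case $d=1$ gives an independent check of the coefficient in \eqref{eq:rve}. Here $1/\AD=\theta^R/\Ai+(1-\theta^R)/\Ae$, and $A^\star$ is given by the same formula with $\theta$. The derivative of $\AD$ with respect to $\theta^R$ at $\theta^R=\theta$ is
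$$
(A^\star)^2\Big(\frac1{\Ae}-\frac1{\Ai}\Big)=\frac1{1-\theta}\,\frac{A^\star(\Ai-A^\star)}{\Ai}.
$$
Since $N_A=1/A$, this equals $P/(1-\theta)$.

\subsection{Isotropic phases with power-law radii}

Let $\Ai=a_{\rm int}I$ and $\Ae=a_{\rm ext}I$. By rotation invariance, $A^\star=a^\star I$, and
$$
\frac P{1-\theta}=\frac1{1-\theta}\ \frac{d\,a^\star(a_{\rm int}-a^\star)}{a_{\rm int}+(d-1)a^\star}\ I .
$$
The scalar factor is the derivative of the conductivity with respect to $\theta$ prescribed by Bruggeman's differential scheme, evaluated at the exact value $a^\star$.

Suppose now that $\nu(r>t)\sim c\,t^{-\beta}$ with $d<\beta<2d$. Then $\alpha=\beta/d$, and $\delta_R$ is of order $R^{-d(\beta-d)/\beta}$. Theorem~\ref{th:rve} gives the limit law of the error for $2<\beta<4$ if $d=2$, and for $3<\beta<9/2$ if $d=3$. In these ranges there are two further consequences.

First, the error is asymmetric. Since $\P(M_\alpha(B)<0)=1/\alpha$, a large sample underestimates the effect of the grains with probability tending to $d/\beta>1/2$.

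Second, the variance is misleading. By \eqref{eq:varlow}, the standard deviation of $\AD$ is at least $cR^{-(\beta-d)/2}$, which is much larger than $\delta_R$. For $d=3$ and $\beta=4$, the typical error is of order $R^{-3/4}$, while the standard deviation is at least of order $R^{-1/2}$ and the central limit scale is $R^{-3/2}$.

\begin{thebibliography}{99}

\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Grundlehren Math. Wiss. 352, Springer, 2019.

\bibitem{Avellaneda} M.~Avellaneda. Iterated homogenization, differential effective medium theory and applications. \emph{Comm. Pure Appl. Math.}, 40, 1987.

\bibitem{BFJR} P.~Bella, J.~Fischer, M.~Josien and C.~Raithel. Boundary layer estimates in stochastic homogenization. Preprint, 2024.

\bibitem{BSW} M.~Biskup, M.~Salvi and T.~Wolff. A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. \emph{Comm. Math. Phys.}, 328, 2014.

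\bibitem{Bruggeman} D.A.G.~Bruggeman. Berechnung verschiedener physikalischer Konstanten von heterogenen Substanzen I. \emph{Ann. Phys.}, 416:636--664, 1935.

\bibitem{CELSX} E.~Canc\`es, V.~Ehrlacher, F.~Legoll, B.~Stamm and S.~Xiang. An embedded corrector problem for homogenization. Part I: Theory. arXiv preprint, July 2018.

\bibitem{CW} R.R.~Coifman and G.~Weiss. \emph{Transference Methods in Analysis}. American Mathematical Society, 1977.

\bibitem{DFG} M.~Duerinckx, J.~Fischer and A.~Gloria. Scaling limit of the homogenization commutator for Gaussian coefficient fields. \emph{Ann. Appl. Probab.}, 32, 2022.

\bibitem{DG1} M.~Duerinckx and A.~Gloria. Multiscale functional inequalities in probability: constructive approach. \emph{Ann. H. Lebesgue}, 3, 2020.

\bibitem{DG2} M.~Duerinckx and A.~Gloria. Multiscale second-order Poincar\'e inequalities in probability. arXiv:1711.03158.

\bibitem{DGO} M.~Duerinckx, A.~Gloria and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.}, 377, 2020.

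\bibitem{Eshelby} J.D.~Eshelby. The determination of the elastic field of an ellipsoidal inclusion, and related problems. \emph{Proc. Roy. Soc. London A}, 241:376--396, 1957.

\bibitem{Feller} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd edition. Wiley, 1971.

\bibitem{GN} A.~Gloria and J.~Nolen. A quantitative central limit theorem for the effective conductance on the discrete torus. \emph{Comm. Pure Appl. Math.}, 69, 2016.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39:779--856, 2011.

\bibitem{GO2} A.~Gloria and F.~Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem{GB} Y.~Gu and G.~Bal. Random homogenization and convergence to integrals with respect to the Rosenblatt process. \emph{J. Differential Equations}, 253, 2012.

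\bibitem{GM} Y.~Gu and J.-C.~Mourrat. Scaling limit of fluctuations in stochastic homogenization. \emph{Multiscale Model. Simul.}, 14, 2016.

\bibitem{JS} J.~Jacod and A.N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd edition. Springer, 2003.

\bibitem{JKO} V.~Jikov, S.~Kozlov and O.~Oleinik. \emph{Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.

\bibitem{KLNS} I.~Kaj, L.~Leskel\"a, I.~Norros and V.~Schmidt. Scaling limits for random fields with long-range dependence. \emph{Ann. Probab.}, 35, 2007.

\bibitem{Kanit} T.~Kanit, S.~Forest, I.~Galliet, V.~Mounoury and D.~Jeulin. Determination of the size of the representative volume element for random composites: statistical and numerical approach. \emph{Int. J. Solids Struct.}, 40, 2003.

\bibitem{LP} G.~Last and M.D.~Penrose. Martingale representation for Poisson processes with applications to minimal variance hedging. \emph{Stochastic Process. Appl.}, 121, 2011.

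\bibitem{LPbook} G.~Last and M.D.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{Meyers} N.G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa}, 17, 1963.

\bibitem{Milton} G.W.~Milton. \emph{The Theory of Composites}. Cambridge University Press, 2002.

\bibitem{Nolen} J.~Nolen. Normal approximation for a random elliptic equation. \emph{Probab. Theory Related Fields}, 159:661--700, 2014.

\bibitem{Surgailis} D.~Surgailis. Scaling limits of nonlinear functions of random grain model, with application to Burgers' equation. \emph{Stochastic Process. Appl.}, 174, 2024.

\bibitem{Trauthwein} T.~Trauthwein. Quantitative CLTs on the Poisson space via Skorohod estimates and $p$-Poincar\'e inequalities. \emph{Ann. Appl. Probab.}, 35, 2025.

\end{thebibliography}

\end{document}
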